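\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{quoted}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cV}{\mathcal V}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Hypersurfaces without a Hyperplane Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that closed symplectic submanifolds of codimension two are very flexible in ambient dimension at least six. For $n\ge 3$, every finitely presented group is the fundamental group of a symplectic hypersurface of $\CP^n$, in every large enough degree. In each large degree there are infinitely many isotopy classes of such hypersurfaces. Thus the Lefschetz hyperplane theorem fails for symplectic hypersurfaces, and the symplectic isotopy problem has a negative answer in every $\CP^n$ with $n\ge3$. Similar statements hold in all closed integral symplectic manifolds. The proofs combine the h-principle for Liouville cobordisms (Eliashberg and Murphy), the h-principle for open symplectic submanifolds (Gromov), and a new extension result in Donaldson's theory.
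\end{abstract}

\maketitle

\section{Introduction}

An h-principle reduces a question in geometry to a question in homotopy theory. For symplectic submanifolds, Gromov~\cite{Gr} proved one in codimension at least four, and one in codimension two when the submanifold is open. Closed submanifolds of codimension two are left out.

That case lies next to the existence problem for symplectic forms. If a closed even-dimensional manifold $M$ is stably almost complex, then $M\times\RR^2$ is symplectic, and one would like to put $M$ in symplectic position inside it. Cannas da Silva~\cite{CdS} showed that $M$ can always be mapped there so that the induced form degenerates only along folds. As spheres show, the folds cannot in general be removed. We ask here how much topology a closed submanifold of codimension two can have when it is honestly symplectic and the ambient manifold is fixed.

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with $[\omega]$ integral. Fix a hermitian line bundle $L\to X$ with a connection of curvature $-2\pi i\omega$. In this paper a {\em hypersurface} is a symplectic submanifold of real codimension two. A closed hypersurface has {\em degree $k$} if it is Poincar\'e dual to $k\,c_1(L)$.

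Donaldson~\cite{Do} constructed hypersurfaces of every large degree. They behave like hyperplane sections of a projective manifold. They satisfy the Lefschetz theorem, so $\pi_1(D)\cong\pi_1(X)$ when $n\geq3$, and in each large degree they form a single isotopy class~\cite{Au}.

Whether every symplectic curve in $\CP^2$ is isotopic to an algebraic one is the {\em symplectic isotopy problem}. The answer is yes up to degree $17$~\cite{ST}. Some other 4-manifolds behave differently. Fintushel and Stern~\cite{FS} found homologous, non-isotopic symplectic tori, and Auroux found disconnected curves of large degree in $T^4$ (see~\cite{Gi2}). We know of no earlier example, in any projective space, of a smooth symplectic hypersurface that is not isotopic to an algebraic one.

From now on $n\ge3$.

\begin{theorem}\label{A}
Let $K$ be a finite connected simplicial complex with $\dim K\le n-1$. For every large enough $k$, the manifold $X$ contains a closed connected hypersurface $D$ of degree $k$ with
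\[
\pi_1(D)\cong\pi_1(X)*\pi_1(K).
\]
If $\dim K\le n-2$, then $K$ is a homotopy retract of $D$.
\end{theorem}

In particular, every finitely presented group is the fundamental group of a symplectic 4-manifold {\em in $\CP^3$}. Gompf~\cite{Go} had realized all such groups by abstract symplectic 4-manifolds.

Fixing the degree does not restore finiteness, even if the hypersurface is also fixed as a symplectic manifold.

\begin{theorem}\label{B}
For every large enough $k$ there is a closed connected symplectic manifold which has infinitely many symplectic embeddings into $X$ as a hypersurface of degree $k$, all homotopic to each other, whose complements are pairwise not homotopy equivalent.
\end{theorem}

In projective space the required degree does not grow with the dimension.

\begin{theorem}\label{C}
There is an integer $d_0$ with the following property. For all $n\ge3$ and $d\geq d_0$, the space $\CP^n$ contains infinitely many closed connected hypersurfaces of degree $d$ whose complements are pairwise not homotopy equivalent.
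\end{theorem}

So for large $n$ the isotopy problem has a negative answer even in the Fano range $d\le n$. These theorems do not prescribe the diffeomorphism type of the hypersurface. They leave open the existence conjecture for symplectic forms on closed manifolds~\cite{El}, as well as the isotopy problem in $\CP^2$.

The construction has three steps:
\begin{enumerate}
\item build a Liouville domain $P$ of dimension $2n-2$ such that $P/\partial P$ carries the topology of $K$;
\item embed $P$ symplectically in a Darboux ball of $X$;
\item extend $P$ to a closed hypersurface without disturbing that topology.
\end{enumerate}
Step (2) is Gromov's h-principle. Step (3) is Proposition~\ref{extension}, which says that a hypersurface prescribed along a concave boundary can be continued through the whole manifold. The idea is to add to a Donaldson section a multiple of an equation of the given hypersurface. This multiple is huge near the boundary and decays exponentially away from it.

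The same proposition gives step (1). We remove from a ball the complement of a neighborhood of $K$, and give what remains a Liouville structure by the theorem of Eliashberg and Murphy~\cite{EMu}. The concave boundary is overtwisted and cannot be filled, but we can find a hypersurface $P$ that avoids it. The first Liouville domains with homology above the middle dimension are due to McDuff~\cite{Mc}; see also~\cite{Ge,MNW}.

The transversality we need is due to Donaldson~\cite{Do}, Ibort, Mart\'inez-Torres and Presas~\cite{IMP}, and Mohsen~\cite{Mo}. Hypersurfaces that avoid an isotropic submanifold or a Weinstein domain appear in~\cite{AGM,MT}. Mark and Tosun~\cite{MT} point out that Donaldson's hypersurfaces cannot in general avoid a Liouville domain. Our transition region is closely related to the open books of Giroux and Mohsen~\cite{Gi1}. The braiding used for Theorem~\ref{B} follows an idea of~\cite{FS}.

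The paper is arranged as follows. \S\ref{s:caps} fixes terminology and recalls quantitative transversality. \S\ref{s:ext} proves the extension result. \S\ref{s:cob} and \S\ref{s:open} carry out steps (1) and (2). \S\ref{s:proofs} proves the three theorems.

\section{Liouville Domains and Caps}\label{s:caps}

A {\em Liouville cobordism} is a compact manifold $W$ with a 1-form $\lambda$ such that $d\lambda$ is symplectic and the Liouville vector field is transverse to the boundary. The field points outward along $\partial_+W$ and inward along $\partial_-W$. When $\partial_-W$ is empty, $W$ is a {\em Liouville domain}.

A closed submanifold of real codimension one which is transverse to a locally defined Liouville field will be called a {\em contact level}. Near it, $\lambda=e^t\alpha$ for a contact form $\alpha$. Write $\xi=\ker\alpha$, let $R$ be the Reeb field, and put $\phi=e^t$. A compatible almost complex structure $J$ is {\em cylindrical} if it is independent of $t$, preserves $\xi$, and sends $\partial_t$ to $R$. Then $\lambda=-d\phi\circ J$, so that $d\phi+i\lambda$ is complex linear.

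\begin{definition}
A {\em cap} is a compact connected symplectic manifold $(Z,\omega)$ with boundary $Y$, together with a hermitian line bundle $L$ with connection of curvature $-2\pi i\omega$ and a collar $[0,4a]\times Y$ of $Y=\{t=0\}$. On the collar we require that $\omega=d\lambda$ with $\lambda=e^t\alpha$, and that $L$ is trivialized with connection $d-2\pi i\lambda$.
\end{definition}

Given a compatible $J$, all norms refer to the metric $\omega(\cdot,J\cdot)$. For a section $s$ of $L^k$ we split $\nabla s=\partial s+\db s$. If $|\partial s|>|\db s|$ along $s^{-1}(0)$, then the zero set is regular and symplectic, and $s$ induces the symplectic orientation of its normal bundle~\cite{Do}. The letters $C$ and $c$ denote positive constants independent of $k$.

Call a section $\tau$ of $L^k$ {\em $\kappa$-bounded} if
\[
|\nabla^m\tau|\le\kappa k^{m/2}\quad(m=0,1,2),\qquad
|\nabla^m\db\tau|\le\kappa k^{m/2}\quad(m=0,1).
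\]

\begin{quoted}[Mohsen~\cite{Mo}]
Let $N$ be a symplectic manifold, not necessarily compact, with $J$ and $L$ as above. Let $H\subset N$ be a closed submanifold and let $\kappa,\varepsilon>0$. There is $\eta>0$ such that, for all large $k$, any $\kappa$-bounded section $\tau$ of $L^k$ can be changed by an $\varepsilon$-bounded section so as to satisfy the following. At each point of $H$, either $|\tau|\ge\eta$, or $|\ell\circ\nabla\tau|_{TH}|\ge\eta k^{1/2}$ for every real linear form $\ell$ of norm one on the fiber of $L^k$.
\end{quoted}

For a subbundle $E$ of the tangent bundle, put
\[
m_E(\tau)=\max\bigl(|\tau|,\;k^{-1/2}\,|\nabla\tau|_E|\bigr).
\]
If $\tau$ is $\kappa$-bounded, this function is $Ck^{1/2}$-Lipschitz.

\begin{lemma}\label{tau}
Let $Z$ be a cap, with $J$ cylindrical on the collar. Let $H_1,\dots,H_r$ be closed submanifolds of $\Int Z$, and let $E_i\subset TH_i$ be subbundles of corank one. There are $\kappa,\eta>0$ and, for all large $k$, a $\kappa$-bounded section $\tau$ of $L^k$ such that $m_{TZ}(\tau)\ge\eta$ on $Z$ and $m_{E_i}(\tau)\ge\eta$ on $H_i$.
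\end{lemma}

\begin{proof}
Let $N=Z\cup\bigl((-1,0]\times Y\bigr)$. The double of a slight enlargement of $Z$ embeds in $N\times\CC$ as a closed submanifold containing $Z\times\{0\}$. Apply Mohsen's theorem to this submanifold and the zero section, and restrict the result to $N\times\{0\}$. This gives a lower bound for $m_{TZ}$ on $Z$.

Now apply the theorem in $N$ to $H_1,\dots,H_r$ in turn. Each time take $\varepsilon$ less than half of the lower bounds already obtained, so that these survive up to a factor of two. To pass from $TH_i$ to $E_i$, choose $\ell$ so that $\ell\circ\nabla\tau$ vanishes on the line orthogonal to $E_i$ in $TH_i$.
\end{proof}

\section{Extension of Hypersurfaces}\label{s:ext}

\begin{proposition}\label{extension}
Let $Z$ be a cap of dimension $2n\geq6$. Let $\sigma:Y\to\CC$ be a smooth function whose zero set $\Gamma$ is regular and possibly empty. Assume that $\Gamma$ is a contact submanifold and that $\sigma$ induces the symplectic orientation of its normal bundle. Regard $\sigma$ as a function on the collar, independent of $t$.

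Then for all large $k$ there is a section $s$ of $L^k$, equal to a positive multiple of $\sigma$ near $Y$, whose zero set is a regular, positively cooriented hypersurface $D$. Up to homotopy equivalence:
\begin{enumerate}
\item[(a)] $Z$ is obtained from $D$ by attaching cells of dimension $\ge n$;
\item[(b)] $Z\setminus D$ is obtained from $Y\setminus\Gamma$ by attaching finitely many cells of dimension $\le n$.
\end{enumerate}
Given a contact level $S\subset\Int Z$, with Liouville form $\lambda_S$ near it, we can also arrange that:
\begin{enumerate}
\item[(c)] the Liouville field of $\lambda_S|_D$ crosses $S$ transversally, in the same direction as that of $\lambda_S$, and $S$ is obtained from $D\cap S$ by attaching cells of dimension $\ge n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1: the section.} We may assume that $R$ is tangent to $\Gamma$. Indeed, let $R_\Gamma$ be the Reeb field of $\alpha|_\Gamma$. Choose a function $h$ which is $C^0$-close to $1$, with $h=1$ and $dh=\iota_{R_\Gamma}d\alpha$ along $\Gamma$. The Reeb field of $h\alpha$ is tangent to $\Gamma$. Replacing $\alpha$ by a suitable constant multiple of $h\alpha$ only moves $Y$ slightly into the collar. We may also assume that the collar misses $S$.

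Put $\xi_\Gamma=\xi\cap T\Gamma$. Choose $J$ cylindrical near $S$ and on the collar. Along $\Gamma$, let it preserve $\xi_\Gamma$ and its symplectic complement in $\xi$, and let it make $d\sigma$ complex linear on that complement. Then $\db\sigma$ vanishes wherever $\sigma$ does. Since the zero set is regular,
\begin{equation}\label{sigma}
|\db\sigma|\le C|\sigma|,\qquad |\sigma|+|d\sigma|\ge c .
\end{equation}

Let $Y_0=\{2a\}\times Y$ and $\Gamma_0=\{2a\}\times\Gamma$. Take $\tau$ from Lemma~\ref{tau}, applied to $Y_0$, $\Gamma_0$ and $S$ with their contact distributions. On the collar consider the section
\[
u=\exp\bigl(-2\pi k(e^t-e^{2a})\bigr)
\]
of $L^k$. It satisfies $\nabla u=-2\pi k\,u\,(d\phi+i\lambda)$, so $\db u=0$.

Fix two cut-off functions of $t$, independent of $k$. The function $\psi_+$ equals $1$ for $t\le3a$, and vanishes near $t=4a$ and off the collar. The function $\psi_-$ vanishes near $t=0$, and equals $1$ for $t\ge a$ and off the collar. Set
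\[
s=\psi_+u\sigma+\psi_-\tau .
\]
We have $\psi_+u|\sigma|\le|s|+C$, and $u\le1$ on the support of $d\psi_+$. Hence \eqref{sigma} gives
\begin{equation}\label{dbar}
|\db s|\le C(1+|s|)\quad\text{on } Z .
\end{equation}

Let $\Omega$ be the part of the collar where $u>1/k$. For large $k$ we have $\psi_+=1$ on $\Omega$, so there
\begin{equation}\label{nabla}
\nabla s=u\,d\sigma-2\pi k\,u\sigma\,(d\phi+i\lambda)+\nabla(\psi_-\tau).
\end{equation}
Outside $\Omega$ we have $\psi_-=1$ and
\begin{equation}\label{outside}
|s-\tau|\le C/k,\qquad |\nabla(s-\tau)|\le C,\qquad|\nabla\db(s-\tau)|\le C .
\end{equation}

{\em Step 2: slow points.} Call a point {\em slow} if $|\nabla s|\le k^{1/2}(1+|s|)$ there. At a slow point of $\Omega$, evaluate \eqref{nabla} on $\partial_t$. As $d\sigma(\partial_t)=0$, we get
\[
k\,u|\sigma|\le Ck^{1/2}(1+u|\sigma|).
\]
For large $k$ this gives $u|\sigma|\le Ck^{-1/2}$. Then \eqref{nabla} gives $u|d\sigma|\le Ck^{1/2}$. By \eqref{sigma}, every slow point of $\Omega$ therefore satisfies
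\begin{equation}\label{slow}
u|\sigma|\le Ck^{-1/2},\qquad 1/k<u\le Ck^{1/2}.
\end{equation}
In particular it lies within distance $Ck^{-1}\log k$ of $Y_0$, where $\psi_-=1$. At such a point
\[
|\nabla\db(u\sigma)|=|\nabla(u\,\db\sigma)|\le C(k\,u|\sigma|+u)\le Ck^{1/2}.
\]
Together with \eqref{outside}, this shows that at all slow points of $Z$
\begin{equation}\label{second}
|s|\le C,\qquad|\nabla\db s|\le Ck^{1/2}.
\end{equation}

{\em Step 3: transversality.} Let $\delta=\min(\eta/4,1)$. We claim that for large $k$
\begin{equation}\label{trans}
\max\bigl(|s|,\,k^{-1/2}|\nabla s|\bigr)\ge\delta\quad\text{on } Z .
\end{equation}
Outside $\Omega$ this follows from \eqref{outside} and $m_{TZ}(\tau)\ge\eta$. Suppose that it fails at $p\in\Omega$. Then $p$ is slow, so \eqref{slow} holds at $p$, and $|\tau(p)|\le\delta+o(1)$.

The distance from $p$ to $Y_0$ is $o(k^{-1/2})$, so $m_\xi(\tau)\ge\eta-o(1)$ at $p$. This forces $|\nabla\tau|_\xi|\ge(\eta-o(1))k^{1/2}$. On $\xi$, formula \eqref{nabla} reads
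\[
\nabla s=u\,d\sigma+\nabla\tau .
\]
It follows that $u\ge ck^{1/2}$ at $p$, and hence $|\sigma|\le C/k$ by \eqref{slow}. If $\Gamma$ is empty this is already a contradiction.

Otherwise $p$ is within distance $Ck^{-1}\log k$ of $\Gamma_0$. Extend $\xi_\Gamma$ to a subbundle $\xi'\subset\xi$ near $\Gamma$, independent of $t$. Since $d\sigma$ vanishes on $\xi_\Gamma$, we have $|d\sigma|_{\xi'}|\le C|\sigma|$. So $|u\,d\sigma|_{\xi'}|\le Ck^{-1/2}$ at $p$, which gives $m_{\xi'}(\tau)\le\delta+o(1)$ there. This contradicts $m_{\xi'}(\tau)\ge\eta$ on $\Gamma_0$, and proves \eqref{trans}.

By \eqref{dbar} and \eqref{trans}, $|\partial s|>|\db s|$ along $D=s^{-1}(0)$ for large $k$. Thus $D$ is a regular, positively cooriented hypersurface.

{\em Step 4: Morse theory.} We follow Donaldson's argument. On $Z\setminus D$ let $f=\log|s|^2$ and $\vartheta=\nabla s/s$. Then $df=2\operatorname{Re}\vartheta$ and $d\vartheta=-2\pi ik\omega$. Also
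\[
df\circ J=-2\operatorname{Im}\vartheta+4\operatorname{Im}(\db s/s).
\]
Differentiate this identity and evaluate it on $(v,Jv)$ for a unit vector $v$. The result is
\begin{equation}\label{levi}
\nabla df(v,v)+\nabla df(Jv,Jv)=-4\pi k+O\bigl(|\nabla(\db s/s)|+|df|\bigr).
\end{equation}

At a critical point of $f$ we have $|\partial s|=|\db s|$, so the point is slow by \eqref{dbar}. By \eqref{dbar} and \eqref{second}, $|\nabla s|\le C$ there. By \eqref{trans}, $|s|\ge\delta$. The error term in \eqref{levi} is therefore $O(k^{1/2})$, and the Hessian has negative trace on every complex line. A subspace on which the Hessian is non-negative then contains no complex line, so it has dimension at most $n$.

The critical set is compact. After a $C^2$-small perturbation near it, $f$ is a Morse function whose indices are all at least $n$.

Near $Y$ we have $s=u\sigma$, so $\partial_tf<0$. For small $\varepsilon$ the set $\{|s|\le\varepsilon\}$ is a tubular neighborhood of $D$. The gradient of $f$ enters $\{|s|\ge\varepsilon\}$ through $\{|s|=\varepsilon\}$ and leaves it through $Y$. Reading the resulting handle decomposition in the two directions gives (a) and (b).

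{\em Step 5: the level $S$.} Near $S$ we have $s=\tau$. Let $\xi_S$ and $\phi_S$ be the contact distribution and the function attached to $S$. At a point of $D\cap S$,
\[
|\partial s|_{\xi_S}|\ge ck^{1/2},\qquad|\partial s|\le Ck^{1/2}.
\]
So the complex hyperplane $T=\ker\partial s$ contains a vector $\partial_t+v$ with $v\in\xi_S$ and $|v|\le C$. Hence $|d\phi_S|_T|\ge c$. On a complex subspace, the symplectic dual of $\lambda_S$ is the gradient of $\phi_S$. Since $TD$ is within $Ck^{-1/2}$ of $T$, the derivative of $\phi_S$ along the Liouville field of $\lambda_S|_D$ is at least $c^2-Ck^{-1/2}$, which is positive.

At a critical point of $f|_S$ we have $|\nabla s|_{\xi_S}|\le C$, so $|s|\ge\eta$ and $|df|\le Ck^{1/2}$. The Hessian of $f|_S$ differs from $\nabla df$ by $O(|df|)$. By \eqref{levi} it has negative trace on every complex line in $\xi_S$, so its index is at least $n-1$. This proves (c).
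\end{proof}

\section{The h-Principle for Cobordisms}\label{s:cob}

We use the following result, in which overtwistedness has the meaning of~\cite{BEM}.

\begin{quoted}[Eliashberg--Murphy~{\cite[Theorem 1.1]{EMu}}]
Let $W$ be a connected cobordism of dimension at least six between non-empty contact manifolds $(\partial_\pm W,\xi_\pm)$, with $\xi_-$ overtwisted. Let $\omega'$ be a nondegenerate 2-form on $W$ which agrees with the symplectizations of $\xi_\pm$ near the boundary. Then $W$ carries a Liouville cobordism structure $\lambda$ inducing $\xi_\pm$, with $d\lambda$ homotopic to $\omega'$ through nondegenerate forms.
\end{quoted}

Let $\omega_0=d\lambda_0$ be the standard form on $\RR^{2n}$, with $\lambda_0$ its radial primitive.

\begin{lemma}\label{domain}
Let $K$ be as in Theorem~\ref{A}. There is a connected Liouville domain $(P,\lambda_P)$ of dimension $2n-2$, with $c_1(TP)=0$, such that:
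\begin{enumerate}
\item[(i)] $\partial P$ is $(n-3)$-connected, and in particular connected;
\item[(ii)] $\pi_1(P/\partial P)\cong\pi_1(K)$, and $K$ is a homotopy retract of $P/\partial P$;
\item[(iii)] there is a smooth embedding $P\to\RR^{2n}$ whose differential is homotopic, through injective bundle maps, to a symplectic bundle map.
\end{enumerate}
\end{lemma}

\begin{proof}
By general position $K$ embeds in $S^{2n}$. Let $T$ be a smooth regular neighborhood of it. Remove from $S^{2n}$ a small open ball lying in $\Int T\setminus K$, and identify the rest with the unit ball $B\subset\RR^{2n}$. Then $W=T\cap B$ is a connected cobordism from $\partial_-W=\partial T$ to $\partial_+W=\partial B$, and $W/\partial_+W\cong T\simeq K$.

By~\cite{BEM}, the almost contact structure that $\omega_0$ induces on $\partial_-W$ is homotopic to an overtwisted contact structure. We may thus deform $\omega_0$ near $\partial_-W$ to a form $\omega'$ as in the theorem above, with $\xi_+$ the standard structure on the sphere. We obtain a Liouville form $\lambda$ on $W$ such that $d\lambda$ is homotopic to $\omega_0$ through nondegenerate forms.

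Multiply $\lambda$ by a small constant. Then $(\partial_+W,\lambda)$ is isomorphic to $(\partial B',\lambda_0)$ for a small star-shaped domain $B'$ in a Darboux chart of $\CP^n$. Glue along this contact level $S$ to form
\[
Z'=W\cup_S(\CP^n\setminus\Int B').
\]
Over the chart, the hyperplane bundle is trivial with connection $d-2\pi i\lambda_0$. Extend it over $W$ as the trivial bundle with connection $d-2\pi i\lambda$. This makes $Z'$ a cap with boundary $\partial_-W$, and $\pi_1(Z')\cong\pi_1(K)$.

Apply Proposition~\ref{extension} to $Z'$ and $S$ with $\sigma=1$, for one large $k$. It gives a {\em closed} hypersurface $D'\subset\Int Z'$. By (a), the pair $(Z',D')$ is $(n-1)$-connected. So $D'$ is connected and $\pi_1(D')\cong\pi_1(K)$. Put
\[
P=D'\cap W,\qquad O=D'\setminus\Int W,\qquad\lambda_P=\lambda|_P .
\]
By (c), $P$ is a Liouville domain and the pair $(S,\partial P)$ is $(n-2)$-connected. As $S$ is a sphere, (i) follows. It also follows that $P$ and $O$ are connected.

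The set $O$ lies in the simply connected manifold $\CP^n\setminus\Int B'$, so $\pi_1(O)\to\pi_1(D')$ is trivial. Hence $P/\partial P=D'/O$ has fundamental group $\pi_1(K)$. Since $\dim K\le n-1$, the inclusion $K\subset Z'$ deforms into $D'$. The composition
\[
K\to D'\to P/\partial P\to W/\partial_+W\simeq K
\]
is homotopic to the identity. This proves (ii).

The homotopy from $d\lambda$ to $\omega_0$ yields bundle automorphisms $\Phi_r$ of $TW$, for $0\le r\le1$, with $\Phi_0=\mathrm{Id}$ and $\Phi_1^*\omega_0=d\lambda$. Their restrictions to $TP$ show that the inclusion $P\subset W\subset\RR^{2n}$ satisfies (iii). Finally, $(TW,d\lambda)$ is a trivial symplectic bundle, and the normal bundle of $P$ is the trivial bundle $L^k|_P$. So $c_1(TP)=0$.
\end{proof}

\section{The h-Principle for Open Hypersurfaces}\label{s:open}

\begin{quoted}[Gromov~{\cite[\S3.4.2]{Gr}}; see~{\cite[Theorem 12.1.1]{EMi}}]
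Let $(N_1,\omega_1)$ be an open symplectic manifold, and let $(N_2,\omega_2)$ be symplectic with $\dim N_2\ge\dim N_1+2$. Let $\iota_0:N_1\to N_2$ be an embedding with $\iota_0^*[\omega_2]=[\omega_1]$, whose differential is homotopic through injective bundle maps to a symplectic bundle map. Then $\iota_0$ is isotopic to an embedding $\iota$ with $\iota^*\omega_2=\omega_1$.
\end{quoted}

Write $\Delta_\varepsilon\subset\CC$ for the closed disk of radius $\varepsilon$, with coordinate $w$, and $\lambda_\CC$ for the radial primitive of the area form.

\begin{lemma}\label{embed}
Let $P$ be as in Lemma~\ref{domain}. After $\lambda_P$ is rescaled, there are $\varepsilon>0$ and a symplectic embedding of $P\times\Delta_\varepsilon$ into a Darboux ball of $X$, near whose image $L$ is trivial with connection $d-2\pi i(\lambda_P+\lambda_\CC)$.
\end{lemma}

\begin{proof}
Apply Gromov's theorem to $\Int P$ and $\RR^{2n}$, and shrink $P$ slightly by the Liouville flow. After rescaling, we have a symplectic embedding $\iota$ of a neighborhood of $P$ into a Darboux ball of $X$. Its normal bundle is trivial because $c_1(TP)=0$. So $\iota$ extends symplectically to $P\times\Delta_\varepsilon$ for some $\varepsilon$.

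The closed form $\iota^*\lambda_0-\lambda_P$ has cohomology class $\sum a_i[d\theta_i]$ for some real numbers $a_i$ and maps $\theta_i:P\to\RR/\ZZ$. Replace $P\times\{0\}$ by the graph of $w=\rho\,e^{2\pi iN\theta_1}$, where $0\le\rho<\varepsilon$ and $N\in\ZZ$. This leaves the induced symplectic form unchanged and adds $\pi\rho^2N[d\theta_1]$ to the class. We can choose $\rho$ and $N$ with $\pi\rho^2N=-a_1$.

Repeat this for each $i$, taking a new tubular neighborhood each time. In the end $\lambda_0-\lambda_P-\lambda_\CC$ is exact on $P\times\Delta_\varepsilon$. On the Darboux ball $L$ is trivial with connection $d-2\pi i\lambda_0$, and a change of gauge finishes the proof.
\end{proof}

Round off the corners of $P\times\Delta_\varepsilon$ to obtain a Liouville domain $V\subset X$, with Liouville form $\lambda_P+\lambda_\CC$, that contains $P\times\Delta_{\varepsilon/2}$. Then
\[
Z=X\setminus\Int V
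\]
is a cap. The manifold $P$ is connected with non-empty boundary, so $V$ is a regular neighborhood of a complex of dimension at most $2n-3$. By general position, the inclusion induces an isomorphism $\pi_1(Z)\cong\pi_1(X)$.

\section{Proofs of the Theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Proposition~\ref{extension} to $Z$ with $\sigma=w|_{\partial V}$. For every large $k$ it gives a hypersurface $D_Z\subset Z$ with boundary $\partial P\times\{0\}$. Both $D_Z$ and $P\times\{0\}$ are tangent to the Liouville field near $\partial V$. So $D=P\cup D_Z$ is a smooth closed hypersurface. Extending $s$ over $V$ by a positive multiple of $w$ shows that $D$ has degree $k$.

By (a), $D_Z$ is connected and $\pi_1(D_Z)\cong\pi_1(Z)\cong\pi_1(X)$. The connected manifold $\partial P$ lies in a ball of $X$, so its fundamental group maps trivially to $\pi_1(D_Z)$. Van Kampen's theorem gives
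\[
\pi_1(D)\cong\pi_1(X)*\pi_1(P/\partial P)\cong\pi_1(X)*\pi_1(K).
\]

Since $\partial P$ is $(n-3)$-connected, the map $P\to P/\partial P$ is $(n-2)$-connected. If $\dim K\le n-2$, the map $K\to P/\partial P$ of Lemma~\ref{domain}(ii) therefore lifts to $P$ up to homotopy. The composition $K\to P\subset D\to P/\partial P\to K$ is then homotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take for $K$ a 2-torus, so that $\pi_1(P/\partial P)=\ZZ^2$. We braid three parallel copies of $P$ inside $V$ and keep the outer part of the hypersurface fixed.

{\em The hypersurfaces.} Fix a collar of $\partial P$ on which $\lambda_P=r\alpha_P$, with $\partial P=\{r=1\}$. Let $\gamma<\varepsilon/40$. We choose:
\begin{itemize}
\item a function $g:P\to(0,\gamma]$ which equals $\gamma r^{1/2}$ near $\partial P$ and is constant off the collar;
\item a map $\theta:P\to\RR/\ZZ$ which vanishes on the collar and induces the first projection $\ZZ^2\to\ZZ$;
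\item a smooth loop $b=(b_1,b_2,b_3)$ of triples of distinct points in the unit disk, representing the pure braid $(\beta_1\beta_2^{-1})^3$, where $\beta_1,\beta_2$ are the standard generators.
\end{itemize}
For $j\ge0$, let $P_j\subset V$ be the zero set of
\[
p_j=\prod_{i=1}^3\bigl(w-g\,b_i(j\theta)\bigr).
\]
It consists of three disjoint graphs over $P$. On each graph, $w$ takes values in a fixed ray over the collar, and in a fixed curve off the collar. So $\omega$ restricts to $d\lambda_P$ on each graph. Near $\partial V$ the graphs are independent of $j$ and tangent to the Liouville field.

For $|w|\ge10\gamma$ we have $|p_j/p_0-1|<1$. Interpolating linearly between $p_j$ and $p_0$ over $10\gamma\le|w|\le20\gamma$, we get a function $\sigma_j$ on $V$ with zero set $P_j$. Its restriction $\sigma$ to $\partial V$ is independent of $j$.

Apply Proposition~\ref{extension} once, to $Z$ and $\sigma$. For any large $k$ we obtain closed connected hypersurfaces $D_j=P_j\cup D_Z$. Each is the zero set of a continuous section $s_j$ of $L^k$ which is a positive multiple of $\sigma_j$ on $V$, and so each has degree $k$. The $D_j$ are images of a single symplectic manifold under symplectic embeddings. These embeddings are homotopic by a linear homotopy in $w$.

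{\em The invariant.} Let $C_j=X\setminus D_j$, and let
\[
\widetilde C_j=\{y\in L|_{C_j}:y^k=s_j\}
\]
be its $k$-fold cyclic cover. We shall prove:
\begin{itemize}
\item[($*$)] for each prime $q$ not dividing $k$, there is $j$ such that $H_*(\widetilde C_j;\ZZ)$ has $q$-torsion.
\end{itemize}
A finite complex has finitely many $k$-fold covers, and their homology has torsion at only finitely many primes. So ($*$) implies that the $C_j$ fall into infinitely many homotopy types, which proves the theorem.

Let $\Lambda=\ZZ[e^{2\pi i/k}]$ and let $\mathfrak q$ be a prime of $\Lambda$ above $q$. Let $\FF$ be either $\CC$ or $\Lambda/\mathfrak q$. The homology $H_*(\widetilde C_j;\FF)$ splits into the groups $H_*(C_j;\FF_\zeta)$. Here $\zeta$ runs over the $k$th roots of unity, and $\FF_\zeta$ is the associated local system of rank one. Each of these groups is computed from a finite complex of free $\Lambda$-modules, so its dimension over $\Lambda/\mathfrak q$ is at least its dimension over $\CC$. It is enough to find $j$, $\zeta$ and a degree in which the inequality is strict.

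We may assume $k\ge4$, and fix $\zeta$ with $\operatorname{Re}\zeta<-1/2$. By (b), $C_j$ is obtained from $V\setminus P_j$ by attaching cells of dimension at most $n$. As $2n-2>n$,
\[
H_{2n-2}(C_j;\FF_\zeta)\cong H_{2n-2}(V\setminus P_j;\FF_\zeta).
\]
Up to homotopy, $V\setminus P_j$ is a bundle over $P$ whose fiber is a disk with three punctures. Together with its local system, it is pulled back by $j\theta$ from the bundle over the circle defined by $b$.

Since $\zeta\ne1$ in $\FF$, the twisted homology of the fiber is a 2-dimensional space $\cV$ concentrated in degree one. Braids act on it by the reduced Burau representation at $\zeta$ (see~\cite{KT}):
\[
\beta_1\mapsto\begin{pmatrix}-\zeta&1\\0&1\end{pmatrix},\qquad
\beta_2\mapsto\begin{pmatrix}1&0\\ \zeta&-\zeta\end{pmatrix}.
\]
The matrix of $\beta_1\beta_2^{-1}$ has determinant $1$ and trace $1-\zeta-\zeta^{-1}$. Over $\CC$ this trace is greater than $2$. Let $A$ be the cube of this matrix. The two generators of $\ZZ^2$ act on $\cV$ by $A^j$ and by the identity.

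The Serre spectral sequence and Poincar\'e--Lefschetz duality give
\[
H_{2n-2}(V\setminus P_j;\FF_\zeta)\cong H_{2n-3}(P;\cV)\cong H^1(P,\partial P;\cV).
\]
Because $\partial P$ is connected, the last group is the space of crossed homomorphisms $\pi_1(P)\to\cV$ that vanish on $\pi_1(\partial P)$. These are the crossed homomorphisms $\ZZ^2\to\cV$, that is, the pairs $(v_1,v_2)$ with $(A^j-1)v_2=0$. Therefore
\[
\dim H_{2n-2}(C_j;\FF_\zeta)=2+\dim\ker(A^j-1).
\]
Let $j\ge1$ be the order of $A$ in the finite group $\mathrm{GL}_2(\Lambda/\mathfrak q)$. The dimension is $4$ over $\Lambda/\mathfrak q$. It is $2$ over $\CC$, where $A$ has no eigenvalue of modulus one. This proves ($*$).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $D\subset\CP^n$ be a closed connected hypersurface of degree $d\ge2$. Write it as the regular, positively cooriented zero set of a smooth section $s$ of $\mathcal O(d)$. View $s$ as a homogeneous function on $\CC^{n+1}$. Then $F=s^{-1}(1)$ is the $d$-fold cyclic cover of $\CP^n\setminus D$. This cover is unique, because $H_1(\CP^n\setminus D)\cong\ZZ/d$.

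We shall construct a closed connected hypersurface $D^+\subset\CP^{n+1}$ of degree $d$ whose corresponding cover $F^+$ satisfies
\begin{equation}\label{join}
\widetilde H_{i+1}(F^+;\ZZ)\cong\widetilde H_i(F;\ZZ)^{\,d-1}.
\end{equation}
Let $d_0$ be the bound of Theorem~\ref{B} for $\CP^3$. By ($*$), \eqref{join} and induction on $n$, every prime not dividing $d$ then occurs as torsion in one of these covers, for each $n\ge3$ and $d\ge d_0$. The theorem follows as before.

Identify the complement of a point in $\CP^{n+1}$ with the total space of $\mathcal O(1)\to\CP^n$. Let $z$ be the fiber coordinate, and put $D^+=\{z^d=\varepsilon s\}$. This is a cover of $\CP^n$ totally branched along $D$, so it is connected.

Choose a compatible $J$ on $\CP^n$ for which $\nabla s$ is complex linear along $D$. Then $|\db s|\le C|s|$. The horizontal and vertical spaces of $\mathcal O(1)$ are orthogonal for the Fubini--Study form, so $J$ lifts to a compatible structure on the total space. Along $D^+$, the antilinear part of the derivative of $z^d-\varepsilon s$ has norm at most $C\varepsilon|s|=C|z|^d$. The linear part has norm at least $c|z|^{d-1}$, and it is nonzero where $z=0$. For small $\varepsilon$, the coordinate $|z|$ is small on all of $D^+$. Hence $D^+$ is symplectic.

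To prove \eqref{join} we use the join argument of Oka~\cite{Ok}. Project $F^+=\{\varepsilon s(x)=z^d-1\}$ to the $z$-plane. Away from the $d$th roots of unity, homogeneity makes this a fiber bundle with fiber $F$. The preimage of a suitable small disk around a root is homeomorphic to a star-shaped set $\{|s|<\mathrm{const}\}$, so it is contractible. Deform the plane into the union of these disks with thin bands joining them to the origin. We see that $F^+$ is homotopy equivalent to $F$ with $d$ cones on $F$ attached. This gives \eqref{join}.
\end{proof}

\end{document}
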